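\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Aff}{{\mathbb{A}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\dd}{{\mathbf{d}}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Claim}{Claim}[Theorem]
\numberwithin{equation}{section}

\begin{document}

\title[H\'enon maps with a long cycle]
{H\'enon maps with a long cycle: moduli spaces of general type
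and uniform boundedness over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the variety which parametrizes the H\'enon maps
of a given degree together with a point of period $n$.
We prove that if $n$ is large, then all its subvarieties of positive
dimension are of general type and have big cotangent bundle.
We also prove the uniform boundedness conjecture and a Lang-type lower
bound for the canonical height for non-isotrivial H\'enon maps over
function fields of characteristic zero, with constants depending only on
the degree and the gonality.
Arbitrary compositions of generalized H\'enon maps are allowed.
The main ingredient is a count of escaping critical points at a place of
degeneration. It forces the points of small height to satisfy a
differential equation of bounded degree.
\end{abstract}

\maketitle

\section*{Introduction}

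\subsection{Motivation and statements}

Let $K$ be a field of characteristic zero, and let
$\dd=(d_1,\dots,d_r)$ be a sequence of integers $d_j\geq 2$.
By a \emph{H\'enon map} of multidegree $\dd$ over $K$ we mean an
automorphism $f=f_r\circ\dots\circ f_1$ of $\Aff^2_K$, where
\[
f_j(x,y)=(y,\ p_j(y)-a_jx),\qquad
p_j(y)=y^{d_j}+\sum_{i=0}^{d_j-2}p_{j,i}\,y^i
\]
with $a_j\in K^\times$ and $p_{j,i}\in K$. We call the $a_j$ and the
$p_{j,i}$ the \emph{coefficients} of $f$. The degree of $f$ is
$d:=d_1\cdots d_r$.
By Friedland and Milnor \cite{FM}, every polynomial automorphism of the
complex plane of dynamical degree $d>1$ is conjugate to such a map, and
to only finitely many of them.
Thus the affine variety $\HH_{\dd}$ of coefficients serves as a moduli
space. We put
\[
\HH_{\dd}(n):=\{(f,P)\in\HH_{\dd}\times\Aff^2\mid
\text{$P$ has exact period $n$ under $f$}\}.
\]
This is the counterpart of the modular curve $Y_1(n)$ for H\'enon maps.

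Moduli spaces are expected to become of general type when enough level
structure is added. For abelian varieties with a full level structure of
high level, Brunebarbe \cite{brunebarbe} proved this for all the
subvarieties at once. For endomorphisms of projective spaces with marked
points, the problem is discussed by Doyle and Silverman \cite{DS}, and
Blanc, Canci and Elkies \cite{BCE} proved that the quadratic rational
maps with a point of period $6$ form a surface of general type.
Our first goal is to solve this problem for H\'enon maps.

\begin{Theorem}[cf. Theorem~\ref{generaltype}]\label{introA}
For each $d\geq 2$ there is an integer $n_0$ with the following property.
Let $n\geq n_0$, let $\dd$ be a multidegree with product $d$, and let $Y$
be a smooth projective model of an irreducible complex subvariety of
$\HH_{\dd}(n)$ of positive dimension. Then $Y$ is of general type, and
its cotangent bundle is big.
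\end{Theorem}

Our second goal concerns rational points.
When $K$ is a number field or the function field of a curve, we have the
height $h(f)$ of the coefficients of $f$, and the canonical height
$\hat h_f$ on $K^2$ (cf. \cite{silverman,kawaguchi}), which vanishes at
the periodic points. The conjecture of Morton and Silverman \cite{MS} and
Lang's conjecture on heights on elliptic curves have the following
analogue (cf. \cite{ingram,problems}).

\begin{Conjecture}\label{UBC}
Let $K$ be a number field or a function field, and let $d\geq2$. There
are $N$ and $c>0$ such that any H\'enon map $f$ of degree $d$ over $K$,
with $h(f)>0$ if $K$ is a function field, has at most $N$ periodic points
in $K^2$ and satisfies $\hat h_f(P)\geq c\,h(f)$ at all the other points
$P\in K^2$.
\end{Conjecture}

Over a function field, the condition $h(f)>0$ means that some
coefficient of $f$ is non-constant.
For a single map, the finiteness of the set of rational periodic points
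goes back to Silverman \cite{silverman} over number fields, and is due
to Ingram \cite{ingram} and to Gauthier and Vigny \cite{GV} over function
fields. The closest uniform result that we know is the following one,
which we quote in the case of a function field.

\begin{Theorem}[Ingram \cite{ingram}]
Let $f(x,y)=(y,\,y^2+b+x)$, where $b\in K$ is non-constant and has at
most $s$ poles. There are $N$ and $c>0$, depending only on $K$ and $s$,
such that any $P\in K^2$ either is periodic of period at most $N$ or
satisfies $\hat h_f(P)\geq c\,h(b)$.
\end{Theorem}

Bounds over function fields which do not depend on the number of bad
places were obtained for unicritical polynomials by Doyle and Poonen
\cite{DP} and by Looper \cite{looper}, and for abelian varieties by
Looper and Yap \cite{LY}. We prove such a bound for all H\'enon maps.
Let $k$ be an algebraically closed field of characteristic zero and let
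$B$ be a smooth projective curve over $k$ of genus $g$.

\begin{Theorem}[cf. Theorem~\ref{genus}]\label{introB}
For any $d\geq2$ and $A>0$, there are $N$ and $\epsilon>0$ depending only
on $d$ and $A$ with the following property. Let $f$ be a H\'enon map of
degree $d$ over $k(B)$ with $h(f)>0$. If more than $N$ points
$P\in k(B)^2$ satisfy $\hat h_f(P)\leq\epsilon\,h(f)$, then
\[
2g-2>A\,h(f).
\]
\end{Theorem}

\begin{Theorem}[cf. Theorem~\ref{gonality}]\label{introC}
Conjecture~\ref{UBC} holds for $K=k(B)$, with $N$ and $c$ depending only
on $d$ and on the gonality of $B$.
\end{Theorem}

We do not compute the constants, and we do not prove
Conjecture~\ref{UBC} over number fields or in positive characteristic.
A consequence over number fields is given in Corollary~\ref{numberfield}.

\subsection{Ideas}

A point $P$ over a function field can be differentiated, and $f$ acts on
the pairs $(P,\partial P)$ by an automorphism $\tilde f$ of $\Aff^4$. The
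use of such prolongations is familiar from the work of Grauert
\cite{grauert} and Buium \cite{buium}. If $P$ is periodic and
$2g-2\leq A\,h(f)$, then all the points of the orbit of $(P,\partial P)$
have height $O(h(f))$.

We compare this with the growth of the derivative of $f^m$.
We choose five functions on $\Aff^4$, three of which are coordinates at
time $0$ and two at time $m$. They satisfy a polynomial relation of
degree $O(d^m)$, one of whose coefficients is a discriminant. We show
that the height of this discriminant is at least of order $m\,d^mh(f)$,
by counting escaping critical points at each place where $f$ degenerates.
Over $\CC$, the link between escaping critical points and Lyapunov
exponents of H\'enon maps is due to Bedford and Smillie \cite{BS5}, and
Cantat and Dujardin \cite{CD} estimate these exponents along diverging
families. We prove directly the uniform non-archimedean estimate that we
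need.

The points of small height on a hypersurface of large height lie on a
second hypersurface. Hence, once $m$ is large, the pairs
$(P,\partial P)$ satisfy an equation of bounded degree. Finally we show
that a proper subvariety invariant under $\tilde f$ lies over finitely
many points of the plane, and this bounds the number of the points $P$.

The argument does not require $\partial$ to be a derivation of the
function field of the curve. We may differentiate in any direction along
a curve in a variety $Y$, and this gives the positivity of $\Omega_Y$.

\subsection{Organization}

In \S~\ref{sec:inv} we study the subvarieties invariant under $\tilde f$.
The local estimates are proved in \S~\ref{sec:local}, and the auxiliary
equation is constructed in \S~\ref{sec:aux}. The main theorems are
deduced in \S~\ref{sec:concl}.

\subsection{Conventions and terminology}

All fields have characteristic zero. There are finitely many multidegrees
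with a given product $d$, so we fix one. We extend $d_j$, $a_j$ and $p_j$
to all $j\in\ZZ$ with period $r$. Let $x_0,x_1$ be the coordinates of
$\Aff^2$, and define polynomials $x_j$ for all $j\in\ZZ$ by
\begin{equation}\label{rec}
x_{j+1}+a_jx_{j-1}=p_j(x_j).
\end{equation}
Then $x_j\circ f=x_{j+r}$, and $K[x_0,x_1]=K[x_i,x_{i+1}]$ for any $i$.
Define positive rational numbers $D_j$ by $D_1=1$ and $D_{j+1}=d_jD_j$.
For $j>i$, the polynomial $x_j\in K[x_i][x_{i+1}]$ is monic of degree
$D_j/D_{i+1}$ in $x_{i+1}$.

A \emph{function field} is a field $K=k(B)$ as above. For $v\in B(k)$ we
put $|\cdot|_v=e^{-\ord_v(\cdot)}$, and for a tuple $u=(u_i)$ of elements
of $K$ we put
\[
h(u):=\sum_v\log\max\{1,\max_i|u_i|_v\}.
\]
This is the degree of the polar divisor of $u$. The height of a H\'enon
map or of a polynomial is that of the tuple of its coefficients. We put
\[
\hat h_f(P):=\limsup_{m\to\infty}d^{-m}h(f^m(P))
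+\limsup_{m\to\infty}d^{-m}h(f^{-m}(P)).
\]
Both terms are in fact limits, but we only need the evident inequalities
$\hat h_f\circ f^{\pm1}\leq d\,\hat h_f$.
For a vector bundle $\mathcal E$, we denote by $\PP(\mathcal E)$ the
space of its quotients of rank one, and we call $\mathcal E$ big if
$\OO_{\PP(\mathcal E)}(1)$ is big.

\section{Invariant subvarieties of the prolongation}\label{sec:inv}

In this section $f$ is a H\'enon map over a field $K$, and
$R:=K[x_0,x_1]$.

\subsection{Reduced monomials}

A \emph{reduced monomial} is a finite product $\prod_{j\in\ZZ}x_j^{e_j}$
with $0\leq e_j<d_j$. Its \emph{weight} is $\sum_je_jD_j$. Distinct
reduced monomials have distinct weights, because
$\sum_{i\leq l<j}(d_l-1)D_l<D_j$. Bases of this kind were used by Bousch
\cite{bousch}.

\begin{Lemma}\label{basis}
The reduced monomials form a basis of $R$. Let $\wt(u)$ be the largest
weight which occurs in $u\in R$, with $\wt(0)=-\infty$. Then
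\[
\wt(uu')=\wt(u)+\wt(u'),\qquad \wt(u\circ f)=d\,\wt(u).
\]
\end{Lemma}

\begin{proof}
By (\ref{rec}), a monomial in the $x_j$ which is not reduced is a linear
combination of monomials with fewer factors. Hence the reduced monomials
span $R$. A reduced monomial of weight $e$ which involves only the $x_j$
with $j>i$ is monic of degree $e/D_{i+1}$ in $K[x_i][x_{i+1}]$. This
proves the linear independence. It also shows that
$\wt(u)=D_{i+1}\deg_{x_{i+1}}u$ for all sufficiently negative $i$, which
gives the first formula. The second follows from $D_{j+r}=dD_j$.
\end{proof}

Only the nonzero constants have weight zero. Since an iterate of a
H\'enon map is a H\'enon map, we recover a fact due to Bedford and
Smillie \cite{BS1}.

\begin{Corollary}\label{nocurve}
If $u\in R$ satisfies $u\circ f=\mu u$ with $\mu\in K^\times$, then $u$
is constant. No curve in $\Aff^2$ is periodic under $f$.
\end{Corollary}

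For a sequence $u=(u_j)_{j\in\ZZ}$ in an $R$-algebra we put
\[
L_j(u):=u_{j+1}-p_j'(x_j)u_j+a_ju_{j-1}.
\]
If $\kappa x=(\kappa_jx_j)_j$ with $\kappa_j\in K$, then (\ref{rec})
gives
\begin{equation}\label{Lkappa}
L_j(\kappa x)=\kappa_{j+1}p_j(x_j)-\kappa_jx_jp_j'(x_j)
+a_j(\kappa_{j-1}-\kappa_{j+1})x_{j-1}.
\end{equation}

\begin{Lemma}\label{rigid}
Let $u=(u_j)$ be a sequence in $R$ and let $\mu\in K^\times$. Suppose
that
\[
u_{j+r}=\mu\,u_j\circ f,\qquad \wt L_j(u)<(d_j-1)D_j
\]
for all $j$. Then $u_j=\kappa_jx_j$ with $\kappa_j\in K$ and
$\kappa_{j+1}=d_j\kappa_j$.
\end{Lemma}

\begin{proof}
We may assume $u\neq0$. We first show that $\wt u_j=D_j$ for all $j$.
There is a $j$ such that $u_j\neq0$ and $\wt u_{j-1}\leq\wt u_j$. Indeed,
otherwise the weights would increase strictly as we move to the left from
a nonzero term $u_j$, whereas $\wt u_{j-r}=d^{-1}\wt u_j$. For such a
$j$, the weight $(d_j-1)D_j+\wt u_j$ of $p_j'(x_j)u_j$ exceeds those of
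$u_{j-1}$ and $L_j(u)$. Therefore
\[
\wt u_{j+1}-D_{j+1}=\wt u_j-D_j,
\]
and $j+1$ has the same property as $j$. Thus $\wt u_l-D_l$ is constant
for $l\geq j$. This number is multiplied by $d$ when $l$ is replaced by
$l+r$, so it is zero for every $l\in\ZZ$.

We can now write uniquely $u_j=\kappa_jx_j+u_j'$ with $\wt u_j'<D_j$, and
we have $u'_{j+r}=\mu\,u_j'\circ f$. Both $L_j(u)$ and $L_j(u')$ have
weight less than $D_{j+1}$. Hence the coefficient of $x_j^{d_j}$ in
(\ref{Lkappa}) vanishes, that is, $\kappa_{j+1}=d_j\kappa_j$. As $p_j$
has no term of degree $d_j-1$, we obtain
\[
\wt L_j(\kappa x)\leq\max\{(d_j-2)D_j,\ D_{j-1}\}<(d_j-1)D_j.
\]
So $u'$ satisfies the hypotheses of the lemma, and the first step shows
that $u'=0$.
\end{proof}

\subsection{The prolongation}

A \emph{tangent vector} $\dot f$ at $f$ is a collection of elements
$\dot a_j\in K$ and polynomials $\dot p_j\in K[y]$ of degree at most
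$d_j-2$, with period $r$ in $j$. Let $x_0,x_1,w_0,w_1$ be the coordinates
of $\Aff^4$. We define $w_j\in R[w_0,w_1]$ for all $j$ by the derivative
of (\ref{rec}):
\begin{equation}\label{linrec}
L_j(w)=\dot p_j(x_j)-\dot a_jx_{j-1}.
\end{equation}
The right-hand side has weight less than $(d_j-1)D_j$. The
\emph{prolongation} of $f$ along $\dot f$ is the automorphism
$\tilde f=(x_r,x_{r+1},w_r,w_{r+1})$ of $\Aff^4$. It covers $f$, is
affine on the fibers of the projection $\Aff^4\to\Aff^2$, and satisfies
$w_j\circ\tilde f=w_{j+r}$. Its linear part is the tangent map $Tf$.

The case of dimension three below includes a proof that $f$ preserves no
algebraic foliation, which is a theorem of Brunella \cite{brunella}.

\begin{Proposition}\label{invariant}
Suppose that $K$ is algebraically closed and $\dot f\neq0$. Let
$Z\subsetneq\Aff^4$ be an irreducible closed subvariety which is periodic
under $\tilde f$. Then the image of $Z$ in $\Aff^2$ is a point.
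\end{Proposition}

\begin{proof}
Replacing $r$ by a multiple, we may assume $\tilde f(Z)=Z$. Suppose that
the image is not a point. By Corollary~\ref{nocurve} it is dense, so
$\dim Z$ is $2$ or $3$.

Suppose $\dim Z=2$. The barycenters of the general fibers of $Z$ define a
rational section $(u_0,u_1)$ of $\Aff^4\to\Aff^2$. It is invariant under
$\tilde f$, since $\tilde f$ is affine on the fibers. Its polar locus is
invariant under $f$, and hence is empty by Corollary~\ref{nocurve}. Let
$u_j\in R$ be the restriction of $w_j$ to this section. Then
$u_{j+r}=u_j\circ f$, and $u$ satisfies (\ref{linrec}). By
Lemma~\ref{rigid} we have $u_j=\kappa_jx_j$ with
$\kappa_j=\kappa_{j+r}=d\kappa_j$, so that $u=0$. Thus
$\dot p_j(x_j)=\dot a_jx_{j-1}$ for all $j$. Since $x_{j-1}$ and $x_j$
are algebraically independent, we get $\dot f=0$, a contradiction.

Suppose $\dim Z=3$. An equation of $Z$ is multiplied by a constant under
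$\tilde f$. Its homogeneous part of highest degree in $(w_0,w_1)$ has
positive degree and is multiplied by a constant under $Tf$. After passing
to an iterate, the same holds for one of its irreducible factors $\Psi$,
which is a binary form of degree $e\geq1$ over $R$. If $e\geq2$, then the
discriminant of $\Psi$ is nonzero, and it is multiplied by a constant
under $f$ because the Jacobian of $f$ is constant. It is therefore a
nonzero constant, and $\{\Psi=0\}\subset\Aff^2\times\PP^1$ is an
irreducible finite \'etale cover of $\Aff^2$ of degree $e$. This is
impossible in characteristic zero.

Hence $\Psi=u_1w_0-u_0w_1$, where $(u_0,u_1)$ is a polynomial vector
field which $Tf$ sends to a constant multiple of itself. Let $u_j$ be the
derivative of $x_j$ along this vector field. Then $L_j(u)=0$ and
$u_{j+r}=\mu\,u_j\circ f$ for some $\mu\in K^\times$. Lemma~\ref{rigid}
gives $u_j=\kappa_jx_j$ with $\kappa_{j+1}=d_jd_{j-1}\kappa_{j-1}$, while
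(\ref{Lkappa}) gives $\kappa_{j+1}=\kappa_{j-1}$. Thus $u=0$ and
$\Psi=0$, a contradiction.
\end{proof}

\begin{Corollary}\label{zero}
For any $E\geq1$ there are $M_0$ and $N$, depending only on $d$ and $E$,
with the following property. If $\dot f\neq0$ and if
$\Phi\in R[w_0,w_1]$ is a nonzero polynomial of total degree at most $E$,
then the set
\[
\{z\in K^4\mid \text{$\Phi(\tilde f^{\,i}(z))=0$ for all $|i|\leq M_0$}\}
\]
has at most $N$ images in $K^2$.
\end{Corollary}

\begin{proof}
Let $T$ be the variety over $\QQ$ of all the triples $(f,\dot f,\Phi)$ as
in the statement. The equations $\Phi\circ\tilde f^{\,i}=0$ for
$|i|\leq M$ define a decreasing sequence of closed subsets of
$T\times\Aff^4$, which is stationary from some $M_0$ on. Each geometric
fiber of the resulting set over $T$ is a proper closed subset of $\Aff^4$
invariant under $\tilde f$. The number of its irreducible components is
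bounded by B\'ezout's inequality, and each of them lies over one point of
$\Aff^2$ by Proposition~\ref{invariant}.
\end{proof}

\section{Estimates at a place of degeneration}\label{sec:local}

Let $f$ be a H\'enon map over a field with a non-archimedean absolute
value of residue characteristic zero. We extend the field to a complete
algebraically closed field $F$ whose value group is $\RR_{>0}$ and whose
residue field has infinite transcendence degree over $\QQ$. A bar denotes
reduction. We put
\[
\lambda:=\log\max_{j,i}\{1,|a_j|,|p_{j,i}|\}.
\]

\subsection{Escape radii}

Consider the real sequences $(s_j)$ of period $r$ such that
\begin{equation}\label{radii}
(d_j-i)s_j\geq\log|p_{j,i}|,\qquad d_js_j\geq s_{j+1},\qquad
d_js_j\geq s_{j-1}+\log|a_j|
\end{equation}
for all $j$ and $0\leq i\leq d_j-2$. The constant sequence $\lambda$ is a
solution. Any solution is non-negative, since the second inequality gives
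$ds_j\geq s_j$. The termwise infimum of all the solutions is again a
solution, and from now on $(s_j)$ denotes this least one. We have
$0\leq s_j\leq\lambda\leq d\max_ls_l$.

Choose $\pi_j\in F$ of period $r$ with $\log|\pi_j|=s_j$, and put
$y_j:=x_j/\pi_j$. Then (\ref{rec}) becomes
\begin{equation}\label{scaled}
q_j(y_j)=b_jy_{j+1}+c_jy_{j-1},
\end{equation}
where $q_j(y)=\pi_j^{-d_j}p_j(\pi_jy)$, $b_j=\pi_{j+1}\pi_j^{-d_j}$ and
$c_j=a_j\pi_{j-1}\pi_j^{-d_j}$. The polynomial $q_j$ is monic with
integral coefficients and has no term of degree $d_j-1$, and
$|b_j|,|c_j|\leq1$. If all the inequalities (\ref{radii}) were strict for
some $j$, we could decrease $s_j$. Therefore
\begin{equation}\label{minimal}
\text{there is no $j$ with $\bar q_j=y^{d_j}$ and $\bar b_j=\bar c_j=0$.}
\end{equation}
We put $\beta_j:=-\log|b_j|\geq0$. Then
\begin{equation}\label{beta}
\sum_{j=1}^r\beta_j=\sum_{j=1}^r(d_j-1)s_j\geq\lambda/d.
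\end{equation}

\begin{Lemma}\label{escape}
At any point of $F^2$, the following hold.
\begin{enumerate}
\item If $|y_j|>1$ and $|y_j|\geq|y_{j-1}|$, then
$|y_{l+1}|=|y_l|^{d_l}/|b_l|$ for all $l\geq j$.
\item If $|y_j|>1$ and $|y_j|\geq|y_{j+1}|$, then
$|y_{l-1}|=|y_l|^{d_l}/|c_l|$ for all $l\leq j$.
\item If the point is periodic, then $|x_j|\leq e^\lambda$ for all $j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $|y_j|>1$, then $|q_j(y_j)|=|y_j|^{d_j}>|y_j|$. Thus (1) and (2)
follow from (\ref{scaled}) by induction. At a periodic point, (1) applied
to an index where $|y_j|$ is maximal shows that all $|y_j|\leq1$.
\end{proof}

\subsection{Escaping critical points}

We recall some standard facts on a polynomial $Q\in F[z]$ of degree
$D\geq1$. The set $\{\log|Q|\leq t\}$ is in a unique way a finite
disjoint union of closed discs, which we call its discs. Let $\nu(t)$ be
their number. Each of them is mapped onto $\{\log|z|\leq t\}$ with some
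degree $\delta\geq1$, and these degrees add up to $D$. After rescaling
the source and the target to the unit disc, the reduction of $Q$ has
degree $\delta$. Since the residue characteristic is zero, the disc
contains $\delta-1$ zeros of $Q'$. Hence exactly $\nu(t)-1$ zeros of $Q'$
satisfy $\log|Q|>t$. In particular $\nu$ is non-increasing, and
\begin{equation}\label{layer}
\sum_{Q'(z)=0}\log^+|Q(z)|=\int_0^\infty(\nu(t)-1)\,dt.
\end{equation}
Here and below, zeros are counted with multiplicity.

\begin{Proposition}\label{critical}
Let $m\geq2$ and $n=mr+1$, so that $D_n=d^m$. There is a $\xi\in F$ with
$1\leq|\xi|\leq e^\lambda$ such that
\[
\sum_z\log^+|x_n(\xi,z)|\geq(m-2)\,d^{m-3}\lambda,
\]
where $z$ runs through the critical points of the polynomial
$x_n(\xi,\cdot)$.
\end{Proposition}

\begin{proof}
We may assume $\lambda>0$. Let $\kappa$ be the field generated over $\QQ$
by the $\bar b_j$, the $\bar c_j$ and the coefficients of the $\bar q_j$.
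Choose $\xi$ such that $\xi/\pi_0$ is a unit whose reduction is
transcendental over $\kappa$. Put $Q_j(z):=y_j(\xi,z)$ for
$0\leq j\leq n$. Then $Q_0$ is constant, and $\deg Q_j=D_j$ for $j\geq1$.
Since $|\pi_n|\geq1$, it is enough to bound (\ref{layer}) from below for
$Q=Q_n$.

For $1\leq j\leq n$ we put
\[
E_j:=\{z\in F\mid|Q_j(z)|\leq1\},\qquad
t_j:=\sum_{l=j}^{n-1}\frac{D_n}{D_{l+1}}\beta_l.
\]
Applying Lemma~\ref{escape}~(1) at the first index $l$ with $|Q_l(z)|>1$,
we find that $E_1\supset E_2\supset\dots\supset E_n$, and that
\[
\log|Q_n|=\frac{D_n}{D_j}\log|Q_j|+t_j\qquad\text{outside $E_j$.}
\]
On $E_j$ with $j<n$ we have $\log|Q_{j+1}|\leq\beta_j$ by (\ref{scaled}).
By descending induction on $j$, it follows that
\begin{equation}\label{level}
E_j=\{\log|Q_n|\leq t_j\}.
\end{equation}

We call an interval of integers $[i,j]$ a \emph{block} if
$\bar b_{i-1}=\bar b_j=0$ and $\bar b_l\neq0$ for $i\leq l<j$. By
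(\ref{beta}), some $\bar b_l$ vanishes. Hence the blocks form a partition
of $\ZZ$ of period $r$, and each has at most $r$ elements.

\begin{Claim}\label{splitting}
There is a block all of whose translates $[i,j]$ by multiples of $r$,
with $2\leq i\leq j<n$, satisfy $\nu(t_{j+1})\geq D_i+1$.
\end{Claim}

\begin{proof}
Let $[i,j]$ be any block in this range. Let $U$ be a disc of $E_i$, and
let $\delta$ be the degree of $Q_i$ on it. We identify $U$ with the unit
disc, so that the polynomials $Q_l$ with $l\leq i$ become integral. Since
$t_{i-1}>t_i$, it follows from (\ref{level}) that $U$ has smaller radius
than the disc of $E_{i-1}$ which contains it. Hence the reduction of
$Q_{i-1}$ on $U$ is a constant $\alpha$. We define polynomials in $y$
over the residue field by $T_{i-1}=\alpha$, $T_i=y$,
\[
T_{l+1}=\bigl(\bar q_l(T_l)-\bar c_lT_{l-1}\bigr)/\bar b_l
\quad(i\leq l<j),\qquad
T=\bar q_j(T_j)-\bar c_jT_{j-1}.
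\]
By (\ref{scaled}), $b_jQ_{j+1}$ is integral on $U$ with reduction
$T\circ\bar Q_i$.

Suppose that $T$ has two distinct roots. As $\bar Q_i$ has degree
$\delta$ and has $\delta-1$ critical points, $T\circ\bar Q_i$ has at
least $\delta+1$ distinct roots. Each corresponding residue class of $U$
contains a zero of $Q_{j+1}$. These zeros lie in distinct discs of
$E_{j+1}$, because $|b_j|<1$ implies $U\not\subset E_{j+1}$. The degrees
$\delta$ add up to $D_i$. It is therefore enough to find a block such
that $T$ has two distinct roots for all its translates and all $U$.

Assume first that there is a block with $j>i$. Put $e=\deg T_j$, so that
$0<\deg T_{j-1}<e$. We argue as in the theory of approximate roots
\cite{AM}. If $T$ has only one root, then $T=S^{d_j}$ for a polynomial
$S$ with the same leading term as $T_j$. The polynomial
\[
S^{d_j}-T_j^{d_j}=\bigl(\bar q_j(T_j)-T_j^{d_j}\bigr)-\bar c_jT_{j-1}
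\]
has degree less than $(d_j-1)e$, and it is divisible by
$\sum_{l=0}^{d_j-1}S^lT_j^{d_j-1-l}$, which has degree $(d_j-1)e$. So it
is zero. A nonzero polynomial in $T_j$ has degree divisible by $e$, and
hence $\bar c_j=0$ and $\bar q_j=y^{d_j}$. This contradicts
(\ref{minimal}).

It remains to consider the case where all $\bar b_l$ vanish. Then $j=i$
and $T=\bar q_i-\bar c_i\alpha$, which has two distinct roots unless it
equals $y^{d_i}$. If $\bar c_i=0$ for some $i$, then the block $[i,i]$
works by (\ref{minimal}). If no $\bar c_l$ vanishes, then on $U$ we have
$\bar Q_{l-1}=\bar q_l(\bar Q_l)/\bar c_l$ for $1\leq l\leq i-1$. Thus
$\bar Q_0\in\kappa[\alpha]$, and $\alpha$ is transcendental over
$\kappa$. Then $T(0)\neq0$, and every block works.
\end{proof}

Let $2r+1\leq l\leq n-1$. One of the blocks $[i,j]$ of
Claim~\ref{splitting} satisfies $l-2r+1\leq i\leq j<l$. For $t\leq t_l$
we then have $\nu(t)-1\geq D_i\geq d^{-2}D_{l+1}$. Therefore
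\[
\int_0^\infty(\nu(t)-1)\,dt
\geq\sum_{l=2r+1}^{mr}d^{-2}D_{l+1}(t_l-t_{l+1})
=d^{m-2}\sum_{l=2r+1}^{mr}\beta_l,
\]
and the proposition follows from (\ref{beta}).
\end{proof}

\section{The auxiliary equation}\label{sec:aux}

In this section $K=k(B)$ is a function field.

\subsection{Hypersurfaces of large height}

The next lemma is an elementary form of Zhang's inequality between the
height of a variety and its essential minimum \cite{zhang}. It includes a
bound for the degree of the exceptional set.

\begin{Lemma}\label{hypersurface}
Let $G$ be a polynomial in five variables over $K$ of degree
$\delta\geq1$, one of whose coefficients is $1$. Let $H\geq0$, and
suppose $h(G)>64\,\delta H$. Then there is a polynomial of degree at most
$2\delta$ over $K$, not divisible by $G$, which vanishes at every
$u\in K^5$ with $G(u)=0$ and $h(u)\leq H$.
\end{Lemma}

\begin{proof}
Let $V_e$ be the space of polynomials over $k$ in five variables of
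degree at most $e$. We have $\dim V_{2\delta}\leq32\dim V_\delta$. The
polynomial $G$ spans a line subbundle
$\mathcal M\subset V_\delta\otimes\OO_B$ of degree $-h(G)$. The
multiplication $\mathcal M\otimes V_\delta\to V_{2\delta}\otimes\OO_B$ is
injective on every fiber. Its cokernel $\mathcal E$ is thus a vector
bundle with
\[
\deg\mathcal E=h(G)\dim V_\delta,\qquad
\rank\mathcal E\leq32\dim V_\delta.
\]
Evaluation at a point $u$ as in the statement gives a homomorphism
$\mathcal E\to\OO_B(2\delta P_u)$, where $P_u$ is the polar divisor of
$u$. If the required polynomial does not exist, then $\rank\mathcal E$ of
these homomorphisms are generically independent. Their determinant shows
that $\deg\mathcal E\leq2\delta H\rank\mathcal E$, and hence
$h(G)\leq64\,\delta H$.
\end{proof}

\subsection{A relation of large height}

Let $f$ be a H\'enon map over $K$ and let $\dot f$ be any tangent vector
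at $f$ over $K$. Let $m\geq4d^4+2$ and $n=mr+1$. The ring
$K[x_0,x_1,w_0,w_1]$ is free of rank $d^m$ over the polynomial ring
$K[x_0,x_n,w_0,w_1]$. Let
\[
G\in K[x_0,x_n,w_0,w_1][W]
\]
be the monic minimal polynomial of $w_n$. It generates the ideal of
relations among the five functions $x_0,x_n,w_0,w_1,w_n$.

\begin{Proposition}\label{relation}
The total degree and the height of $G$ satisfy
\[
\deg G\leq4d^{m+1},\qquad
\frac{h(G)}{\deg G}\geq\Bigl(\frac{m-2}{4d^4}-1\Bigr)h(f).
\]
\end{Proposition}

\begin{proof}
Let $G_1$ be the norm of $W-w_n$, that is, the characteristic polynomial
of $w_n$. It is a power of $G$. By Gauss's lemma, it is enough to prove
both inequalities for $G_1$. By induction from (\ref{linrec}), we have
\[
w_n=\frac{\partial x_n}{\partial x_1}w_1
+\frac{\partial x_n}{\partial x_0}w_0+\eta
\]
with $\eta\in K[x_0,x_1]$, and each of the three coefficients is a
$K$-linear combination of reduced monomials in $x_0,\dots,x_{n-1}$.

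Extend the absolute value $e^{\deg}$ of $K(x_0,x_n,w_0,w_1,W)$, which is
trivial on $K$, to an algebraic closure. For any conjugate of $x_1$,
consider the corresponding numbers $\ell_j=\log^+|x_j|$. We have
$\ell_0=\ell_n=1$, and $2\ell_j\leq\max\{\ell_{j-1},\ell_{j+1}\}$ for
$0<j<n$ by (\ref{rec}). If $\ell_j>0$, we can move from $j$ in one
direction to an end of $[0,n]$ while at least doubling the value at each
step. Hence $\ell_j\leq2^{-\min\{j,n-j\}}$ and
$\sum_{j=0}^n\ell_j\leq4$. Each conjugate of $W-w_n$ therefore has
logarithmic absolute value at most $4(d-1)+1$, and
$\deg G_1\leq4d\cdot d^m$.

Up to sign, the coefficient of $w_1^{d^m}$ in $G_1$ is the norm
$\Delta(x_0,x_n)$ of $\partial x_n/\partial x_1$. Fix a place $v$, and
let $\lambda_v$ and $\xi$ be as in \S~\ref{sec:local} and
Proposition~\ref{critical}. By the usual formula for a discriminant,
$\Delta(\xi,X)$ is a nonzero integer multiple of
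$\prod_z(X-x_n(\xi,z))$, where $z$ runs through the critical points of
$x_n(\xi,\cdot)$. Taking Gauss norms, we obtain
\[
(m-2)d^{m-3}\lambda_v\leq\log\|\Delta(\xi,X)\|_v
\leq\log\|G_1\|_v+4d^{m+1}\lambda_v.
\]
We have $\sum_v\lambda_v=h(f)$. Summing over $v$ and dividing by
$\deg G_1\leq4d^{m+1}$, we get the second inequality.
\end{proof}

All our results will follow from the next statement. It makes no
assumption on the curve $B$ or on the height of $\dot f$.

\begin{Theorem}\label{key}
For any $C\geq1$ there are $M$ and $N$, depending only on $d$ and $C$,
with the following property. Let $f$ be a H\'enon map of degree $d$ over
a function field $K$ with $h(f)>0$, and let $\dot f\neq0$ be a tangent
vector at $f$ over $K$. Then the set of $z\in K^4$ such that
\[
h(x_j(z),w_j(z))\leq C\,h(f)\qquad\text{for all $|j|\leq M$}
\]
has at most $N$ images in $K^2$.
\end{Theorem}

\begin{proof}
Fix an integer $m>2+4d^4(192C+1)$ and put $n=mr+1$. By
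Proposition~\ref{relation}, we can apply Lemma~\ref{hypersurface} to $G$
with $H=3C\,h(f)$. Substitute $x_0,x_n,w_0,w_1,w_n$ in the polynomial
thus obtained. As it is not divisible by $G$, the result is a nonzero
polynomial $\Phi\in K[x_0,x_1,w_0,w_1]$. Its degree is bounded by a
number $E$ depending only on $d$ and $C$, and it vanishes at every point
of $K^4$ where $h(x_0,x_n,w_0,w_1,w_n)\leq3C\,h(f)$.

Let $M_0$ and $N$ be given by Corollary~\ref{zero}, and put $M=rM_0+n$.
If $z$ belongs to the set in the statement, then
$\Phi(\tilde f^{\,i}(z))=0$ for $|i|\leq M_0$. Corollary~\ref{zero}
completes the proof.
\end{proof}

\section{Conclusions}\label{sec:concl}

\subsection{Subvarieties of the moduli space}

We use the theorem of Boucksom, Demailly, P\u aun and Peternell
\cite{BDPP}: a divisor on a complex projective manifold is
pseudo-effective if it has non-negative degree on the general member of
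every covering family of curves.

\begin{Theorem}[cf. Theorem~\ref{introA}]\label{generaltype}
Let $N$ be the constant of Theorem~\ref{key} for $C=4$, and let $n>N$.
Let $Y$ be a smooth projective model of an irreducible complex subvariety
of $\HH_{\dd}(n)$ of positive dimension. Then $K_Y$ and $\Omega_Y$ are
big.
\end{Theorem}

\begin{proof}
Both properties are birational invariants. We may thus assume that the
coefficients of $f$, taken as affine coordinates, define a morphism
$\phi$ from $Y$ to a projective space. It is generically finite by
Corollary~\ref{nocurve}, so the pull-back $H$ of the hyperplane at
infinity is big. Let $U\subset Y$ be a dense open subset on which the map
to $\HH_{\dd}(n)$ is defined and $\phi$ is an immersion.

Evaluating $x_j$ at the marked point, we regard it as a rational function
on $Y$. For the valuation attached to a prime divisor of $Y$, the number
$\lambda$ of \S~\ref{sec:local} is the multiplicity of that divisor in
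$H$. By Lemma~\ref{escape}~(3), every $x_j$ is therefore a section of
$\OO_Y(H)$, and so is every coefficient of $f$. Their differentials are
sections of $\Omega_Y(2H)$.

\begin{Claim}\label{quotient}
Let $\psi:B\to Y$ be a non-constant morphism from a smooth projective
curve whose image meets $U$. Then every quotient line bundle $\mathcal L$
of $\psi^*\Omega_Y$ satisfies $\deg\mathcal L>\deg\psi^*H$.
\end{Claim}

\begin{proof}
The pull-back $f_B$ of $f$ is a H\'enon map over $K=\CC(B)$ with
$h(f_B)=\deg\psi^*H>0$. Suppose $\deg\mathcal L\leq h(f_B)$. The
differentials of the coefficients generate $\Omega_U$, so one of them has
a nonzero image $s$ in $H^0(B,\mathcal L(2\psi^*H))$. For
$u\in H^0(Y,\OO_Y(H))$, let $\dot u\in K$ be the image of $du$ divided by
$s$. It is a ratio of two sections of $\mathcal L(2\psi^*H)$, so
$h(\dot u)\leq3h(f_B)$.

Applied to the coefficients, this operation gives a tangent vector
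$\dot f$ at $f_B$, one of whose entries is $1$. The sequence
$(\dot x_j)$ satisfies (\ref{linrec}), and
$h(\psi^*x_j,\dot x_j)\leq4h(f_B)$ for all $j$. Hence each of the $n$
distinct points of the marked cycle lifts to the set of
Theorem~\ref{key}. This contradicts $n>N$.
\end{proof}

The claim applies to all the finite covers of $B$ as well. Thus
$\psi^*(\Omega_Y(-H))$ is nef, and in particular it has non-negative
degree. The general member of a covering family of curves meets $U$.
Hence $K_Y-(\dim Y)H$ is pseudo-effective, and $K_Y$ is big.

Let $\varpi:\PP(\Omega_Y)\to Y$ be the projection and let $\zeta$ be the
class of $\OO(1)$. Then $\zeta-\varpi^*H$ has positive degree on every
curve which meets $\varpi^{-1}(U)$. This is clear for a curve in a fiber,
and it is Claim~\ref{quotient} for the others. So $\zeta-\varpi^*H$ is
pseudo-effective. As $\zeta$ is relatively ample and $H$ is big,
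$\zeta+l\varpi^*H$ is big for large $l$. Therefore
$(l+1)\zeta=l(\zeta-\varpi^*H)+(\zeta+l\varpi^*H)$ is big.
\end{proof}

\subsection{Small points and the genus}

\begin{Lemma}\label{compare}
Let $f$ be a H\'enon map over a function field $K$. Then
$h(P)\leq\hat h_f(P)+h(f)$ for all $P\in K^2$.
\end{Lemma}

\begin{proof}
At a place $v$, put $\ell_v=\log\max\{1,|y_0(P)|,|y_1(P)|\}$ in the
notation of \S~\ref{sec:local}. Then $h(P)\leq h(f)+\sum_v\ell_v$.
Suppose $\ell_v>0$. If $|y_1|\geq|y_0|$, then
$\log|y_{mr+1}|\geq d^m\ell_v$ for all $m\geq0$ by
Lemma~\ref{escape}~(1). Otherwise $\log|y_{-mr}|\geq d^m\ell_v$ by
Lemma~\ref{escape}~(2). Since $|x_j|\geq|y_j|$, we obtain
$d^m\sum_v\ell_v\leq h(f^m(P))+h(f^{-m}(P))$. Now let $m\to\infty$.
\end{proof}

\begin{Theorem}[cf. Theorem~\ref{introB}]\label{genus}
For any $A>0$ there are $N$ and $0<\epsilon\leq1$, depending only on $d$
and $A$, with the following property. Let $K$ be a function field of
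genus $g$, and let $f$ be a H\'enon map of degree $d$ over $K$ with
$h(f)>0$ and $2g-2\leq A\,h(f)$. Then at most $N$ points $P\in K^2$
satisfy $\hat h_f(P)\leq\epsilon\,h(f)$.
\end{Theorem}

\begin{proof}
The functions $x_0,\dots,x_{r-1}$ are fixed polynomials in $x_0$, $x_1$
and the coefficients of $f$. By Lemma~\ref{compare}, there is a constant
$C_1$ depending only on $d$ such that they have height at most $C_1h(f)$
at any point where $\hat h_f\leq h(f)$. Let $M$ and $N$ be given by
Theorem~\ref{key} for $C=3C_1+A+2$, and put $\epsilon=d^{-M}$. If
$\hat h_f(P)\leq\epsilon\,h(f)$, then $\hat h_f(f^i(P))\leq h(f)$ for
$|i|\leq M$. Hence $h(x_j(P))\leq C_1h(f)$ for $|j|\leq M$.

Let $t$ be a non-constant coefficient of $f$, and put $\partial=d/dt$.
The differential $dt$ has at most $2g-2+2h(t)$ zeros, and $du$ has at
most $2h(u)$ poles for $u\in K$. Thus
\[
h(\partial u)\leq2h(u)+(A+2)h(f).
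\]
Let $\dot f$ be obtained by applying $\partial$ to the coefficients of
$f$. It is nonzero, since $\partial t=1$. The point $z=(P,\partial P)$
satisfies $w_j(z)=\partial(x_j(P))$, so it belongs to the set of
Theorem~\ref{key}.
\end{proof}

\subsection{Uniform boundedness}

\begin{Theorem}[cf. Theorem~\ref{introC}]\label{gonality}
For any $\gamma\geq1$ there are $N$ and $\epsilon>0$, depending only on
$d$ and $\gamma$, with the following property. Let $K$ be a function
field of gonality at most $\gamma$, and let $f$ be a H\'enon map of
degree $d$ over $K$ with $h(f)>0$. Then at most $N$ points $P\in K^2$
satisfy $\hat h_f(P)\leq\epsilon\,h(f)$. In particular, $f$ has at most
$N$ periodic points in $K^2$, and every other point of $K^2$ satisfies
$\hat h_f(P)>\epsilon\,d^{-N}h(f)$.
\end{Theorem}

\begin{proof}
Let $N$ and $\epsilon$ be given by Theorem~\ref{genus} for $A=4\gamma^2$,
and let $\Sigma$ be the set of points in question. Choose $t\in K$ with
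$[K:k(t)]\leq\gamma$. A finite extension multiplies all the heights by
its degree. We may therefore assume that $K$ is generated over $k(t)$ by
the coefficients of $f$ and the coordinates of the points of $\Sigma$.
These elements have height at most $2h(f)$ by Lemma~\ref{compare}, and at
most $\gamma$ of them suffice to generate $K$.

If $K=k(t)$, then $g=0$. Otherwise, a general $k$-linear combination
$\theta$ of these generators satisfies $K=k(t,\theta)$ and
$[K:k(\theta)]=h(\theta)\leq2\gamma\,h(f)$. The curve is then birational
to a curve in $\PP^1\times\PP^1$, and the adjunction formula gives
$g\leq(\gamma-1)(h(\theta)-1)$. In both cases $2g-2\leq4\gamma^2h(f)$, so
$\#\Sigma\leq N$ by Theorem~\ref{genus}.

If $\hat h_f(P)\leq\epsilon\,d^{-N}h(f)$, then $P,f(P),\dots,f^N(P)$ all
lie in $\Sigma$. Two of them coincide, and $P$ is periodic.
\end{proof}

We end with a consequence over number fields.

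\begin{Corollary}\label{numberfield}
For any $e\geq1$ there is an integer $n_1$, depending only on $d$ and
$e$, with the following property. Let $S\subset\HH_{\dd}$ be a curve over
$\overline{\QQ}$ and let $n\geq n_1$. Then only finitely many pairs
$(f,P)\in\HH_{\dd}(n)(\overline{\QQ})$ satisfy $f\in S$ and
$[\QQ(f,P):\QQ]\leq e$.
\end{Corollary}

\begin{proof}
The inverse image of $S$ in $\HH_{\dd}(n)$ is a finite union of points
and curves. Over the function field of each of these curves, we have a
H\'enon map of positive height with $n$ rational periodic points. If $n$
exceeds the constant $N$ of Theorem~\ref{gonality} for $\gamma=2e$, then
each curve has gonality greater than $2e$. By a theorem of Frey
\cite{frey}, which rests on the work of Faltings, such a curve has only
finitely many points of degree at most $e$ over any number field of
definition.
\end{proof}

\end{document}
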